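\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=2cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{main}{Theorem}
\theoremstyle{definition}
\newtheorem{con}[thm]{Conjecture}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak\smallskip}
\def\A{\mathbb A}\def\CC{\mathbb C}\def\RR{\mathbb R}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\GL{\mathrm{GL}}\def\Sp{\mathrm{Sp}}\def\Mp{\mathrm{Mp}}\def\SO{\mathrm{SO}}
\def\FJ{\mathrm{FJ}}\def\PP{\mathcal{FJ}_\psi}\def\MM{\mathcal M}\def\WW{\mathcal W}
\def\Re{\operatorname{Re}}\def\ord{\operatorname{ord}}\def\wt{\widetilde}\def\vi{\varphi}
\def\aut{\mathrm{aut}}

\title[Fourier--Jacobi periods on the discrete spectrum]{Fourier--Jacobi periods on the discrete spectrum and the non-tempered Gan--Gross--Prasad conjecture}
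\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\pi$ and $\pi'$ be arbitrary irreducible discrete automorphic representations of a symplectic and a metaplectic group over a number field, with $A$-parameters $M$ and $N$. We prove that their Fourier--Jacobi period converges. If it is nonzero, we prove that $(M,N)$ is relevant and that $L(z,M,N)$ does not vanish at $z=0$. Haan obtained the last conclusion for two families of non-tempered parameters, inside the associated $L$-packets and under hypotheses on auxiliary central values. We also show that the converse implication, in the form in which he states it, is false.
\end{abstract}
\maketitle

\section{\textbf{Introduction}}

\head{Motivation and context}
The conjectures of Gan, Gross and Prasad \cite{GGP12} relate periods of automorphic forms on classical groups to central values of $L$-functions. Their non-tempered version \cite{GGP20} predicts that a nonzero period imposes two conditions on the $A$-parameters: a combinatorial one, called relevance, and the non-vanishing of a ratio of $L$-functions. We prove both for symplectic and metaplectic groups.

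\head{Fourier--Jacobi periods}
Let $F$ be a number field and $\psi$ a nontrivial character of $F\backslash\A$. Let $G_n=\Sp(W_n)$, where $\dim W_n=2n$, and let $\wt G_n$ be its metaplectic cover. Representations of $G_n$ are regarded as non-genuine representations of $\wt G_n$. For $r=n-m\ge0$ write $W_n=Z\oplus W_m\oplus Z^*$, with $Z$ isotropic of dimension $r$. Let $N_r$ be the unipotent radical of the stabilizer of a full flag in $Z$. Let $\nu$ be the generic Weil representation of $N_r\rtimes\wt G_m$ attached to $\psi^{-1}$ as in \cite{GGP12}, and $\Theta(\xi)$ the theta series of $\xi\in\nu$. For automorphic forms $\vi$ on $\wt G_n(\A)$ and $\vi'$ on $\wt G_m(\A)$, exactly one of them genuine, put
\begin{equation}\label{per}
\FJ(\vi,\xi)(g)=\int_{[N_r]}\vi(ug)\Theta(\xi)(ug)\,du,\qquad
\PP(\vi,\vi',\xi)=\int_{[G_m]}\FJ(\vi,\xi)(g)\vi'(g)\,dg.
\end{equation}

\head{The global GGP conjecture}
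Let $S_b$ be the irreducible representation of $\mathrm{SL}_2(\CC)$ of dimension $b$, and put $S_0=0$. Discrete global $A$-parameters $M$, $N$ of opposite types are \emph{relevant} if they can be written
\begin{equation}\label{rel}
M=\boxplus_i\,\rho_i\boxtimes S_{b_i},\qquad N=\boxplus_i\,\rho_i\boxtimes S_{b_i'},\qquad b_i,b_i'\ge0,\quad |b_i-b_i'|=1,
\end{equation}
with cuspidal $\rho_i$. In terms of completed $L$-functions, put
\[
L(z,M,N)=\frac{L(z+\frac12,M\times N)}{L(z+1,M,\mathrm{Ad})\,L(z+1,N,\mathrm{Ad})},
\]
where $\mathrm{Ad}$ is $\mathrm{Sym}^2$ for the symplectic parameter and $\wedge^2$ for the orthogonal one. Let $\phi_M$ be the $L$-parameter associated with $M$. Let $\Pi^{\aut}_{\phi_M}$ be the set of discrete automorphic representations whose local components all lie in the $L$-packets of $\phi_M$. Haan formulates the conjecture as follows.

\begin{con}[{\cite[Conjecture 1.1]{Ha}, after \cite{GGP20}}]\label{con}
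Let $\pi$ and $\pi'$ be discrete automorphic representations with $A$-parameters $M$ and $N$.
\begin{enumerate}
\item[(i)] If $\PP$ is nonzero on $\pi\boxtimes\pi'\boxtimes\nu$, then $(M,N)$ is relevant.
\item[(ii)] For relevant $(M,N)$ the following are equivalent: (1) $\PP$ is nonzero on some pair in $\Pi^{\aut}_{\phi_M}\times\Pi^{\aut}_{\phi_N}$; (2) $L(z,M,N)|_{z=0}\neq0$.
\end{enumerate}
\end{con}

\head{Known results}
For tempered parameters, Ginzburg, Jiang and Rallis \cite{GJR} introduced the approach to $(1)\Rightarrow(2)$ through residual representations. That implication is due to Yamana \cite{Y} for $n=m$ and to Haan \cite[Theorem 4]{Ha} in every corank. Jiang and Zhang \cite{JZ} proved its Bessel analogue by Rankin--Selberg integrals.

The closest work to ours is \cite{Ha}. Its main theorem gives $(1)\Rightarrow(2)$ for
\begin{equation}\label{fam}
M=(\sigma\boxtimes S_2)\boxplus M',\qquad N=(\sigma\boxtimes S_3)\boxplus N',
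\end{equation}
where $M'$ and $N'$ are tempered and $L(\frac12,M'\times\sigma)\ne0$. Its second theorem treats $M=S_2\boxplus M'$ and tempered $N$, when $n=m$ and $L(\frac12,M')=0$. Haan and Kwon \cite{HK} treat cases in which the smaller group has low rank. For the local non-tempered problem in the Bessel case, see \cite{CCW}.

\head{Main results}

\begin{main}\label{A}
Let $n\ge m\ge0$. Let $\pi$ and $\pi'$ be irreducible subrepresentations of the discrete spectra of $\wt G_n$ and $\wt G_m$, exactly one of them genuine, with $A$-parameters $M$ and $N$.
\begin{enumerate}
\item The integral over $[G_m]$ in \eqref{per} converges absolutely for all smooth vectors in $\pi$, $\pi'$ and $\nu$.
\item If $\PP$ is nonzero on $\pi\boxtimes\pi'\boxtimes\nu$, then $(M,N)$ is relevant and $L(z,M,N)|_{z=0}\ne0$.
\end{enumerate}
\end{main}

The parameters and the corank are arbitrary. Either representation may be cuspidal or residual, and neither has to lie in the associated $L$-packet. By (1), the regularization used in \cite{Ha} is not needed on the discrete spectrum. For the family \eqref{fam}, part (2) removes the hypothesis on $L(\frac12,M'\times\sigma)$.

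\begin{main}\label{B}
\begin{enumerate}
\item Let $F=\QQ$ and let $\rho$ be generated by the cusp form of weight $18$ and level one. The parameters $M=S_2\boxplus\rho$ of $\Mp_4$ and $N=S_3$ of $\Sp_2$ both occur in the discrete spectrum. They are relevant and $L(z,M,N)|_{z=0}\ne0$, but $\Pi^{\aut}_{\phi_M}=\varnothing$.
\item Over any $F$ there are cuspidal representations $\pi$ of $\Mp_2$ and $\pi'$ of $\Sp_2$, with relevant parameters and $L(z,M,N)|_{z=0}\ne0$, such that $\pi_v\otimes\pi'_v\otimes\nu_v$ has a nonzero invariant functional for every $v$, but $\PP$ vanishes on $\pi\boxtimes\pi'\boxtimes\nu$.
\end{enumerate}
\end{main}

Every assertion of Conjecture \ref{con} is thus decided: (i) and $(1)\Rightarrow(2)$ hold, and $(2)\Rightarrow(1)$ fails. The failure comes from a root number. It also shows that the non-emptiness assertion of \cite[Theorem 3(1)]{Ha} needs a sign condition. In Theorem \ref{B}(2), the representation $\pi$ lies outside the associated $L$-packet. One converse statement remains, which we neither prove nor disprove: that $L(z,M,N)|_{z=0}\neq0$ forces a nonzero period on a locally distinguished pair in the $L$-packets, \emph{provided that this pair is automorphic}.

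Like \cite{Ha}, we use the endoscopic classification \cite{Ar,GI18,Li}, and so we inherit its dependence on the twisted weighted fundamental lemma. The Ramanujan conjecture is not assumed.

\head{Strategy of the proofs}
\textbf{Step 1: Poles of Eisenstein series.} We study the Eisenstein series induced from $\sigma|\cdot|^s\otimes\pi$, with $\sigma$ cuspidal and $\pi$ discrete. Suppose that it has a pole at $s_0>0$ and that $\sigma\boxtimes S_{2s_0+1}$ is not a summand of $M$. We show that the polar part is square integrable, and that $L(\frac12,\sigma\times\rho)\ne0$ for every summand $\rho\boxtimes S_{2s_0}$ of $M$. Statements of this kind are due to M\oe glin \cite{M08,M10} for linear groups, with restrictions at the archimedean places.

\textbf{Step 2: Zeta integrals for discrete data.} We extend the integrals of Ginzburg, Jiang, Rallis and Soudry \cite{GJRS} to non-cuspidal $\pi$ and $\pi'$. If $\PP\neq0$, a pole of a certain ratio of $L$-functions produces a residue which again has a nonzero period with $\pi'$.

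\textbf{Step 3: Iteration.} That pole may be cancelled by a vanishing central value, attached to a longer summand of $N$. We avoid the cancellation by treating the summands from the longest to the shortest, replacing $\pi$ by the residue each time.

\head{Organization of the paper}
Section \ref{s2} collects the facts used about packets and asymptotics. Section \ref{s3} contains the unramified computation. Sections \ref{s4} and \ref{s5} carry out Steps 1 and 2. Section \ref{s6} completes the proofs of the main theorems.

\section{\textbf{Preliminary}}\label{s2}

\subsection{Notations}
The symbols $\times$ and $\rtimes$ denote normalized induction. Genuine representations of covers of general linear groups are identified with linear ones by means of the Weil factor $\gamma_\psi$. Thus the Weil representation for $\psi$ has parameter $S_{2n}$. We put $\mathbf r=\mathrm{Sym}^2$ if $\pi$ is genuine, and $\mathbf r=\wedge^2$ otherwise. Over a local field, $u(\delta,b)$ is the Speh representation with parameter $\delta\boxtimes S_b$. Finite sets of places $S$ always contain the archimedean ones.

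Write $W_{n+a}=Z_a\oplus W_n\oplus Z_a^*$, and let the flag defining $N_{r+a}$ begin with a full flag of $Z_a$. Let $P$ be the stabilizer of $Z_a^*$, and $U$ the unipotent radical of the stabilizer of $Z_a$. Then $PU$ is open in $G_{n+a}$, and $N_{r+a}=U\rtimes(N_{\GL_a}\times N_r)$. We induce $\sigma|\cdot|^s\rtimes\pi$ from $P$, and write $\MM(s)$ for its standard intertwining operator. We let $\WW:\sigma\otimes\pi\to\pi$ be given by the Whittaker functional of $\sigma$ for the character $\nu^{-1}$ of $N_{\GL_a}$.

\subsection{$A$-parameters and their packets}
We use the following results of \cite[Theorems 1.5.1, 1.5.2, 2.2.1, Proposition 7.4.1]{Ar} and \cite[\S\S4--6]{Li}. A local parameter has \emph{good parity} if its irreducible summands are all self-dual of the type of the dual group.

\begin{enumerate}
\item[(A1)] Every discrete automorphic representation has a discrete $A$-parameter $M$. Those with parameter $M$ are the $\otimes_v\pi_v$, $\pi_v\in\Pi_{M_v}$, whose characters on the component group multiply to a character $\epsilon_M$. The values of $\epsilon_M$ are products of symplectic root numbers $\epsilon(\frac12,\rho\times\rho')$ and $\epsilon(\frac12,\rho)$ of constituents of $M$.
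\item[(A2)] For a bounded local parameter $Y$, the $L$-packet of $\phi_Y$ lies in $\Pi_Y$, compatibly with the characters. In particular, the trivial character occurs in $\Pi_Y$.
\item[(A3)] The localization $M_v$ is the sum of a parameter $Y$ of good parity, of summands $\delta_i|\cdot|^{y_i}\boxtimes S_{b_i}$, and of the duals of these summands. Here $\delta_i$ is a unitary discrete series and $|y_i|<\frac12$. Each member of $\Pi_{M_v}$ is a subquotient of $\bigl(\times_i u(\delta_i,b_i)|\cdot|^{y_i}\bigr)\rtimes\pi_0$ for some $\pi_0\in\Pi_Y$.
\item[(A4)] Let $Y=\oplus_j\,\delta_j\boxtimes S_{b_j}$ have good parity, and let $\pi_0\in\Pi_Y$. At an archimedean place, $\pi_0$ has the infinitesimal character of $\phi_Y$. At a finite place, suppose that a Jacquet module of $\pi_0$ contains $\tau_1\otimes\dots\otimes\tau_t\otimes *$, with supercuspidal $\tau_i$. Then so does a Jacquet module of $\times_ju(\delta_j,b_j)$.
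\end{enumerate}
The last assertion holds because the sum of the members with a given character is a linear combination of endoscopic transfers, and ordinary and twisted transfer commute with Jacquet functors. See \cite[\S6 and Appendix C]{Xu} and, for the cover, \cite[Theorem 3.1]{Ch}.

\subsection{Asymptotics on Siegel sets}\label{asy}
Let $X_1\subset\dots\subset X_m$ be a full isotropic flag in $W_m$, with stabilizer $B$, and let $Q_j$ be the stabilizer of $X_j$. Let $a_j(y)$ be the central element of the Levi subgroup of $Q_j$ acting on $X_j$ by the positive real idele of module $e^y$. Put $a(t)=\prod_ja_j(t_j)$. A Siegel set consists of the elements $g=u\,a(t)\,c$, where the $t_j$ are bounded below and $u,c$ lie in compact sets. For a function $\Phi$ put $\Phi^\natural(t)=\delta_B^{-1/2}(a(t))\Phi(g)$. All estimates are uniform in $u$ and $c$.

Consider functions $J(t)$ whose derivatives are all $O(e^{C|t|})$. Call $J$ \emph{$j$-negligible} if its derivatives are all $O(e^{C|t|-At_j})$ for every $A$, with $C$ independent of $A$. If $p(\partial_j)J$ is $j$-negligible for a polynomial $p\neq0$, we say that the \emph{$j$-exponents} of $J$ lie among the roots of $p$. By the Leibniz rule, exponents add under multiplication. If $\Phi$ is left $G_m(F)$-invariant and of uniform moderate growth, then $(\Phi-\Phi_{Q_j})^\natural$ is $j$-negligible \cite[I.2.10]{MW}.

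\begin{lem}\label{ode}
Suppose that $p_j(\partial_j)J$ is $j$-negligible for each $j$. Let $\chi$ be a smooth function on $\RR$, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. Then $\prod_jp_j(\partial_j)\bigl(J\prod_i\chi(t_i)\bigr)$ decays faster than any exponential. Moreover $J\prod_i\chi(t_i)=O(e^{\sum\mu_jt_j})$, whenever each $\mu_j$ exceeds the real parts of the roots of $p_j$.
\end{lem}
\begin{proof}
For the first assertion, use at each point the estimate for the largest $t_j$. For the second, convolve with the product of the fundamental solutions of the $p_j(\partial_j)$ supported in $t_j\ge0$.
\end{proof}

\section{\textbf{Unramified Fourier--Jacobi functionals}}\label{s3}

In this section $F$ is $p$-adic, $p$ is odd, $\psi$ is unramified and $\xi^0\in\nu$ is the spherical vector. Let $\pi,\pi'$ be smooth representations generated by spherical Hecke eigenvectors $\vi,\vi'$. Let $\lambda$ be an $N_r\rtimes\wt G_m$-invariant form on $\pi\otimes\pi'\otimes\nu$ which grows polynomially on the translates of any vector. Let $\sigma$ be a generic unramified representation of $\GL_a(F)$, and $f_s$ the spherical section with $\WW f_s(1)=\vi$.

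\begin{prop}\label{unr}
For $\Re s\gg0$,
\[
\int_U\lambda(\WW f_s(u),\vi',u\xi^0)\,du=R(s)\,\lambda(\vi,\vi',\xi^0),\qquad
R(s)=\frac{L(s+\frac12,\sigma\times\pi')}{L(s+1,\sigma\times\pi)\,L(2s+1,\sigma,\mathbf r)}.
\]
\end{prop}

Formulas of this kind appear in \cite{GJRS,Sh}. We need one for arbitrary $\lambda$ and every corank, and derive it from the doubling method, in the spirit of \cite{GS}.

\begin{proof}
\textbf{Step 1: Reduction to $a=1$.} Let $q^{-s_1},\dots,q^{-s_a}$ be the Satake parameters of $\sigma|\cdot|^s$. In the Iwasawa decomposition of $u\in U$, the $\GL_a$-component is an integral matrix. Hence both sides are power series in the $q^{-s_i}$, and we may assume $\Re s_1\gg\dots\gg\Re s_a\gg0$. The normalized Whittaker functional is then $\prod_{i<k}\zeta(1+s_i-s_k)$ times the Jacquet integral. Inserting the latter turns our integral into $a$ successive integrals with $a=1$. Each of them produces an invariant form on the next induced representation. Their values multiply to $R(s)\prod_{i<k}\zeta(1+s_i-s_k)^{-1}$, as required. So assume $a=1$ and $\sigma=\mathbf 1$.

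\textbf{Step 2: Doubling kernels.} Write $W_{k+1}=Fe_k\oplus W_k\oplus Ff_k$, and let $U_k$ be the unipotent radical of the stabilizer of $e_k$ in $G_{k+1}$. Thus $N_{r+1}=U_n\cdots U_m$. For $k>m$ the group $U_k$ acts in $\nu$ by a character $\psi_k$, given by pairing with $e_{k-1}$. Let $\Delta$ be the diagonal in $W_k\oplus W_k^-$. We use two spherical functions with value $1$ at the identity:
\begin{itemize}
\item $D_k^z$, on $\Mp(W_k\oplus W_k^-)$, transforms on the left by $|\det|^z$ under the stabilizer of $\Delta$;
\item $\Phi_k$, on $\Mp(W_{k+1}\oplus W_k^-)$, transforms by $|\det|^{s+k+1}$ under the stabilizer of $Ff_k\oplus\Delta$.
\end{itemize}
Both characters are multiplied by $\gamma_\psi$ if $\pi$ is genuine. We write $\check D_k^z$ for the function with the opposite convention. Our groups always act on the first summand. The unramified doubling identity \cite{PSR,Ga} reads
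\begin{equation}\label{dbl}
\int_{G_k}D_k^z(h)\,h^{-1}\vi\,dh=\frac{L(z-k,\pi)}{d_k(z)}\,\vi
\end{equation}
for a representation $\pi$ of $\wt G_k$. Here $d_k(z)=\zeta(z)\prod_{i=1}^k\zeta(2z-2i)$ in the linear case, and $d_k(z)=\prod_{i=1}^k\zeta(2z-2i+1)$ in the genuine case. We need three further identities.
\begin{enumerate}
\item[(a)] $\Phi_k=D_k^{s+k+1}$ on $\wt G_k$, and $\Phi_k=D_{k+1}^{s+k+1}$ on $U_k\wt G_k$.
\item[(b)] For $k>m$ and $h\in\wt G_k$, the integral $\int_{U_k}\Phi_k(hu)\psi_k(u)\,du$ equals $c_kD_k^{s+k}(h)$ if $he_{k-1}$ is integral, and vanishes otherwise.
\item[(c)] For $h\in\wt G_m$, we have $\int_{U_m}\Phi_m(hu)\,hu\xi^0\,du=c'\,\check D_m^{s+m+1/2}(h^{-1})\,\xi^0$.
\end{enumerate}
In the linear and the genuine case respectively, the constants are
\[
c_k=\frac{\zeta(s+k)}{\zeta(s+k+1)\zeta(2s+2k)},\ \ c'=\frac1{\zeta(s+m+1)};\qquad
c_k=\frac1{\zeta(2s+2k+1)},\ \ c'=\frac{\zeta(s+m+\frac12)}{\zeta(2s+2m+1)}.
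\]

For (a), let $y$ be a primitive vector in a Lagrangian $L$. On the stabilizer of $y$, the spherical function for $L$ equals the one for $L/Fy\subset y^\perp/Fy$ with the same exponent. Apply this to $y=f_k$ and to $y=(e_k,e_k)$.

For (b) and (c), identify $U_k$ with $\Delta\backslash\mathbf U$, where $\mathbf U$ is the Heisenberg group of $W_k\oplus W_k^-$. Write $(h,1)=p\kappa$, with $p$ stabilizing $\Delta$ and $\kappa$ integral. Moving $p$ across $\Delta\backslash\mathbf U$ gives the Jacobian $|\det p|^{-1}$. So the integral in (b) is $D_k^{s+k}(h)$ times the integral of $\Phi_k$ against the character attached to the vector $\kappa(e_{k-1},he_{k-1})\in\Delta$. By right invariance, this vanishes unless that vector is integral, in which case it is primitive. Integration over the centre of $\mathbf U$ gives the rank one Gindikin--Karpelevich factor, $\zeta(s+k)/\zeta(s+k+1)$ or $\zeta(2s+2k)/\zeta(2s+2k+1)$. What remains is
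\[
\int_{F^{2k}}\max(1,\|y\|)^{-2s-2k}\psi(y_1)\,dy=\zeta(2s+2k)^{-1}.
\]

For (c), the Weil representation of $W_m\oplus W_m^-$ is $\nu\otimes\nu^\vee$, and its $\Delta$-invariant functional $\ell$ is the natural pairing. The functional $\Xi\mapsto\int_{\Delta\backslash\mathbf U}\Phi_m(uh)\ell(uh\Xi)\,du$ is invariant under the integral points of $\mathbf U$. It is therefore a multiple of the spherical functional. Under $p$, the functional $\ell$ contributes $\gamma_\psi^{-1}|\det|^{1/2}$, and this gives the dependence on $h$. At $h=1$ the multiple is the rank one Whittaker integral, $1-q^{-s-m-1}$ or $1+q^{-s-m-1/2}$.

\textbf{Step 3: Conclusion.} For $k>m$ put $H_k=U_{k-1}\cdots U_m G_m$ and
$J_k=\int_{H_k}D_k^{s+k}(x)\lambda(\vi,x\vi',x\xi^0)\,dx$.
By (a) and (b), $J_{k+1}=c_kJ_k$. By (a), (c) and \eqref{dbl},
\[
J_{m+1}=c'\,L(s+\tfrac12,\pi')\,\check d_m(s+m+\tfrac12)^{-1}\lambda(\vi,\vi',\xi^0).
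\]
The function $g\mapsto\int_{G_n}\Phi_n(hg)h^{-1}\vi\,dh$ is a spherical section. So the integral $I$ of the proposition satisfies
\[
\frac{L(s+1,\pi)}{d_n(s+n+1)}\,I=\int_{G_n}\int_{U_n}\Phi_n(hu)\lambda(h^{-1}\vi,\vi',u\xi^0)\,du\,dh.
\]
If $n=m$, this is $J_{m+1}$. If $n>m$, apply (b), and write $h^{-1}=v\,\mathrm{diag}(t_1,\dots,t_r)\,h'\kappa$ with $v\in N_r$, $h'\in\wt G_m$ and $\kappa$ integral. Integrality of $he_{n-1}$ means $|t_1|\ge1$. Equivariance under $N_r$ shows that $\lambda(h^{-1}\vi,\vi',\xi^0)=0$ unless $|t_1|\le\dots\le|t_r|\le1$. Hence only units $t_i$ contribute, and the integral is $c_nJ_n=J_{n+1}$. Finally,
\[
d_n(s+n+1)\,c_n\cdots c_{m+1}\,c'\,/\,\check d_m(s+m+\tfrac12)
\]
equals $1$ in the linear case and $\zeta(2s+1)^{-1}$ in the genuine case.
\end{proof}

\section{\textbf{Residual representations}}\label{s4}

We return to a number field. The theory of Eisenstein series in \cite{MW} includes the covers considered here.

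\subsection{Exponents of discrete representations}
The cuspidal components of the normalized constant terms of an automorphic form $\vi$ belong, up to logarithms, to representations $\sigma_1|\cdot|^{x_1}\otimes\dots\otimes\sigma_t|\cdot|^{x_t}\otimes\pi_0$. Here $\sigma_i$ is unitary cuspidal on $\GL_{a_i}$ and $x_i\in\RR$. We call the sequence of the $\sigma_i|\cdot|^{x_i}$ a \emph{word} of $\vi$, and its terms \emph{letters}. A prefix of a word has \emph{size} $\sum a_i$ and \emph{weight} $\sum a_ix_i$, and its \emph{mean} is the weight divided by the size. A \emph{segment} is a sequence $\sigma[p,q]=(\sigma|\cdot|^p,\sigma|\cdot|^{p+1},\dots,\sigma|\cdot|^q)$.

Every nonzero form has a word, possibly empty. A form is square integrable if and only if all nonempty prefixes have negative weight \cite[I.4.11]{MW}. On a general linear group, the criterion modulo the centre is that all proper prefixes have smaller mean than the whole word. In that case the words are segments \cite{MW89}.

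\begin{lem}\label{ext}
A nonzero form on $\GL_j$ has a word $\Delta_1\cdots\Delta_t$, where the $\Delta_i$ are segments with non-increasing means. A nonzero form on $\wt G_n$ has a word $\Delta_1\cdots\Delta_tw$, where the $\Delta_i$ are segments with non-increasing nonnegative means and $w$ is a word of a square-integrable form. One can take $t\ge1$ if the form is not square integrable.
\end{lem}
\begin{proof}
We may exclude square-integrable forms on $\wt G_n$. Among all nonempty prefixes of maximal mean, choose one of minimal size $k$. Consider the part of the constant term along $\GL_k$ whose cuspidal support on $\GL_k$ is the multiset of letters of this prefix. Write it as $\sum_i\vi_{1,i}\otimes\vi_{2,i}$, with both families linearly independent. Every word of $\vi_{1,i}$ is a prefix for $\vi$. By our choice, the criterion above applies to $\vi_{1,i}$, so these forms have a single word, a segment $\Delta_1$. For each word $w'$ of $\vi_{2,1}$, the sequence $\Delta_1w'$ is then a word of $\vi$. Apply induction to $\vi_{2,1}$. The means do not increase, by maximality.
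\end{proof}

\begin{lem}\label{words}
Let $\pi$ be discrete with parameter $M$.
\begin{enumerate}
\item Each letter of $\pi$ is $\rho|\cdot|^x$, with $\rho$ a constituent of $M$ and $x\in\frac12\ZZ$.
\item As a multiset, each prefix is a sum of segments of mean at most $-\frac12$.
\item If a word begins with $\sigma|\cdot|^{-x}$, then $\sigma\boxtimes S_{2x+1}$ is a summand of $M$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By strong multiplicity one, $\phi_M$ is the sum of the letters of a word, their duals, and the $L$-parameter of $\pi_0$.

(2) Apply Lemma \ref{ext} to the part of the constant term determined by the multiset. This rearranges the prefix into another prefix $\Delta_1\cdots\Delta_t$. The mean of $\Delta_1$ is negative, and all the means lie in $\frac12\ZZ$.

(3) By Lemma \ref{ext} there is a word $(\sigma|\cdot|^{-x})\Delta_1\cdots\Delta_tw$. Suppose $t\ge1$ and $\Delta_1=\tau[p,q]$, so that $p\ge-q$. By (2), the prefix $(\sigma|\cdot|^{-x})\Delta_1$ contains all the letters of $\tau[-q-1,q]$. Only one of them can lie outside $\Delta_1$, so $p=-q$. Hence every $\Delta_i$ has mean zero. It follows that $\phi_M=\sigma|\cdot|^x\boxplus\sigma|\cdot|^{-x}\boxplus\phi_{M'}$, where $M'$ is a sum of terms $\rho\boxtimes S_b$. In $\phi_{M'}$ the multiplicity of $\sigma|\cdot|^x$ is at least that of $\sigma|\cdot|^{x+1}$. In $\phi_M$ it is therefore strictly larger, which is the assertion.
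\end{proof}

\subsection{Poles of Eisenstein series}
Let $\sigma$ be unitary cuspidal on $\GL_a$. Let $E(f,s)$ be the Eisenstein series of a $K$-finite flat section $f_s$ of $\sigma|\cdot|^s\rtimes\pi$. The forms in $\pi$ are sums of iterated residues of cuspidal Eisenstein series. Hence so is $E(f,s)$, the residues being taken in variables other than $s$. It is meromorphic, locally with values in a space of functions of uniform moderate growth, and it is holomorphic on $\Re s=0$ \cite[IV.1, VI.2]{MW}.

By the Bruhat decomposition, a word of $E(f,s)$ arises from a word of $\pi$ by inserting one letter, $\sigma|\cdot|^s$ or $\sigma^\vee|\cdot|^{-s}$. The terms in which this letter comes first are $f_s$ and $\MM(s)f_s$. Words of the Laurent coefficients at $s_0$ arise in the same way, with $s=s_0$.

\begin{prop}\label{pole}
Let $s_0>0$, and assume that $\sigma\boxtimes S_{2s_0+1}$ is not a summand of $M$.
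\begin{enumerate}
\item The polar Laurent coefficients of $E(f,s)$ at $s_0$ are square integrable. Their irreducible constituents have the parameter $M^+$ given by $\phi_{M^+}=\phi_M\boxplus\sigma|\cdot|^{s_0}\boxplus\sigma^\vee|\cdot|^{-s_0}$. In particular, there is no pole unless $\sigma$ is self-dual and $2s_0\in\ZZ$.
\item Some $E(f,s)$ has a pole at $s_0$ if and only if $\MM(s)$ has one.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{words}, no word of $\pi$ begins with $\sigma|\cdot|^{s_0}$ or $\sigma^\vee|\cdot|^{-s_0}$. So the components of a Laurent coefficient with these first letters are the corresponding coefficients of $f_s$ and $\MM(s)f_s$. This proves the ``if'' part of (2).

(1) Suppose that a polar coefficient is not square integrable. It then has a word beginning with a segment $\tau[p,q]$ such that $p\ge-q$. Deleting the inserted letter, if it is present, leaves a prefix $w$ for $\pi$. Since $\tau|\cdot|^{-q-1}$ is absent, Lemma \ref{words}(2) shows that $w$ does not contain $\tau|\cdot|^q$. Thus $\tau|\cdot|^q=\sigma|\cdot|^{s_0}$ is the inserted letter. As $f_s$ is holomorphic, $w=\sigma[p,s_0-1]$ is not empty. Its mean is at most $-\frac12$, so $p=-s_0$. This contradicts Lemma \ref{words}(3). The parameter is read off from the cuspidal support, and the last assertion follows from Lemma \ref{words}(1).

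(2) Let $\vi\neq0$ be the leading coefficient of $E(f,s)$ at a pole $s_0$, and suppose that $\MM(s)$ is holomorphic there. Then no word of $\vi$ begins with $\sigma|\cdot|^{-s_0}$. Put $I(s,T)=\langle\Lambda^TE(f,s),\vi\rangle$, where $\Lambda^T$ is Arthur's truncation operator. For generic $s$ this is an exponential polynomial in $T$, of bounded degree. Its exponents $\lambda(s)$ are affine functions of $s$, which we describe in two ways.

First, Langlands' formula \cite[\S4]{Ar80} expresses the truncated inner product of two cuspidal Eisenstein series, at parameters $\mu$ and $\mu'$, as a sum of exponentials $e^{\langle w\mu+w'\bar\mu',T\rangle}$. It is a formal consequence of the formula for the constant terms, and holds equally on the cover. Taking residues, we see that the linear part of $\lambda(s)$ is $\pm s$ on $a$ coordinates and zero on the others.

Second, we have \cite{Ar81,JLR}
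\[
I(s,T+T')=\sum_Q\int_{Q(F)\backslash G_{n+a}(\A)}\Lambda^{T,Q}E(f,s)(g)\,\overline{\vi_Q(g)}\,\Gamma_Q(H(g)-T,T')\,dg.
\]
Here $\Gamma_Q(\cdot,T')$ has compact support on $\mathfrak a_Q$. Its integral against a polynomial times $e^{\langle\mu,\cdot\rangle}$ is an exponential polynomial in $T'$, whose exponents are the projections of $\mu$ to the spaces $\mathfrak a_R^*$ with $R\supset Q$. So $\lambda(s)$ is obtained by adding a word of $E(f,s)$ to a word of $\vi$, and averaging over the general linear blocks of some $R$.

By the first description, the inserted letter fills a whole block of $R$, hence of $Q$. If this is not the first block of $R$, then $\lambda(s_0)$ is negative on the first block, because $\pi$ and $\vi$ are square integrable. If it is the first block, the integral over $\GL_a$ pairs $\vi_Q$ with a cusp form in $\sigma$. It vanishes unless the word of $\vi$ begins with some $\sigma|\cdot|^y$, and then $y\ne\pm s_0$. In all cases $\lambda(s_0)\ne0$.

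Choose a ray $T=T_0+yT_1$ in the positive chamber such that all $\langle\lambda(s_0),T_1\rangle$ are nonzero. On this ray, a fixed power of $\prod_\lambda(\partial_y-\langle\lambda(s),T_1\rangle)$ annihilates $I(s,T)$. Passing to the leading coefficient at $s_0$, we find that $\langle\Lambda^T\vi,\vi\rangle$ is an exponential polynomial in $y$ with nonzero exponents. But it tends to $\|\vi\|^2\ne0$ as $y\to\infty$, a contradiction.
\end{proof}

\subsection{Local intertwining operators}
Write $M=\boxplus_j\,\rho_j\boxtimes S_{b_j}$ with all $b_j\ge1$. For $S$ large, the Gindikin--Karpelevich formula gives
\begin{equation}\label{GK}
\MM(s)=\frac{L^S(2s,\sigma,\mathbf r)}{L^S(2s+1,\sigma,\mathbf r)}\prod_j\frac{L^S(s-\frac{b_j-1}2,\sigma\times\rho_j)}{L^S(s+\frac{b_j+1}2,\sigma\times\rho_j)}\ \bigotimes_{v\in S}\MM_v(s).
\end{equation}
We must bound the poles of the operators $\MM_v(s)$. For linear groups at finite places, the next lemma is due to M\oe glin \cite{M10}.

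\begin{lem}\label{gp}
Over a local field, let $Y=\oplus_j\,\delta_j\boxtimes S_{b_j}$ have good parity, let $\pi_0\in\Pi_Y$, and let $\delta$ be a unitary discrete series of a general linear group. Then the intertwining operator of $\delta|\cdot|^s\rtimes\pi_0$, divided by $\prod_jL(s-\frac{b_j-1}2,\delta\times\delta_j)$, is holomorphic for $\Re s>0$.
\end{lem}

\begin{proof}[Proof at a finite place]
After twisting $\delta$, we may work at a real point $s_0>0$. For a unitary supercuspidal $\varrho$, let $\langle\varrho;x,y\rangle$ be the essentially square-integrable subrepresentation of $\varrho|\cdot|^x\times\varrho|\cdot|^{x-1}\times\dots\times\varrho|\cdot|^y$. Write $\delta|\cdot|^{s_0}=\langle\varrho^\vee;x,y\rangle$, so that $x+y>0$. We say that a representation \emph{begins with} $(z_1,\dots,z_t)$ if one of its Jacquet modules contains $\varrho|\cdot|^{z_1}\otimes\dots\otimes\varrho|\cdot|^{z_t}\otimes*$. For any irreducible $\pi_1$, let $o(\pi_1)$ be the order of the pole at $s_0$ of the operator of $\delta|\cdot|^s\rtimes\pi_1$.

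Suppose $o(\pi_1)>0$. The leading coefficient, evaluated at the identity, kills the sections supported in the open cell. So $\langle\varrho;-y,-x\rangle\otimes\pi_1$ occurs in a term of the geometric lemma attached to another cell; see \cite{HM} for the cover. The general linear part of such a term is the product of an initial piece of $\delta|\cdot|^{s_0}$, the dual of a final piece, and a piece of a Jacquet module of $\pi_1$. The initial piece is empty, since $x>-y$. The dual final piece accounts for a proper initial part of $(-y,\dots,-x)$. Hence $\pi_1$ begins with $(z,z-1,\dots,-x)$ for some $z$ with $-x\le z\le-y$.

Take $z$ minimal. Then $\pi_1\hookrightarrow\tau\rtimes\pi_2$, where $\pi_2$ is irreducible and $\tau$ is an irreducible subquotient of $\varrho|\cdot|^z\times\dots\times\varrho|\cdot|^{-x}$. Any such $\tau$ other than $\langle\varrho;z,-x\rangle$ begins with $(z',\dots,-x)$ for some $z'<z$. So $\tau=\langle\varrho;z,-x\rangle$. The operator for $\tau\rtimes\pi_2$ is a product of three operators. The first moves $\delta|\cdot|^s$ past $\tau$, and converges because $\tau$ has negative central exponent. The second is the operator for $\pi_2$. The third exchanges $\tau$ and $\delta^\vee|\cdot|^{-s}$. At $s_0$ these are unlinked, so the normalized operator is holomorphic \cite[I.6.3]{MW89}, and the normalizing factor has at most a simple pole. Thus $o(\pi_1)\le o(\pi_2)+1$.

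By iteration, $\pi_0\hookrightarrow\tau_1\times\dots\times\tau_o\rtimes\pi_3$, where $o=o(\pi_0)$ and $\tau_i=\langle\varrho;z_i,-x\rangle$ with $z_i\le-y$. The product of the $\tau_i$ is irreducible. So $\pi_0$ begins with a non-increasing sequence whose terms are at most $-y$, and in which $-x$ occurs $o$ times. By (A4), so does $\times_ju(\delta_j,b_j)$.

Let $\delta_j=\langle\varrho;\frac{a_j-1}2,\frac{1-a_j}2\rangle$, and put $B_j=\frac{a_j-b_j}2$ and $A_j=\frac{a_j+b_j}2-1$. The non-increasing sequences with which $u(\delta_j,b_j)$ begins are the initial parts of $(B_j,B_j-1,\dots,-A_j)$ \cite{KL}. Therefore at least $o$ indices $j$ satisfy $-A_j\le-x\le B_j\le-y$ and $B_j+x\in\ZZ$. These are exactly the conditions under which $L(s-\frac{b_j-1}2,\delta\times\delta_j)$ has a pole at $s_0$.
\end{proof}

\begin{proof}[Proof at an archimedean place]
Over $\RR$, each $\delta_j$ is $\mathbf1$ or $\mathrm{sgn}$, in which case we put $k_j=0$, or its parameter is induced from $(z/|z|)^{k_j}$ with $k_j\ge1$. After a twist $\delta$ has the same form, with an integer $k\geq0$. Over $\CC$ we have $\delta_j=\mathbf1$ and $k_j=0$, and we may assume $\delta=(z/|z|)^k$. By good parity, the numbers $k_j+b_j$ are all congruent modulo $2$.

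Embed $\pi_0$ in a principal series. The operator factors into operators on general linear groups and the operator of $\delta|\cdot|^s\rtimes1$, which converges for $\Re s>0$. The former have poles only where two exponents differ by an integer. By (A4), a pole $s_0$ with positive real part therefore satisfies $2s_0+k\equiv k_j+b_j-1\pmod2$. In particular $s_0\in\frac12\ZZ$, and
\begin{equation}\label{odd}
b_j=2s_0\quad\Longrightarrow\quad k+k_j\text{ is odd}.
\end{equation}

We now globalize. Fix an imaginary quadratic field $E$ and a Hecke character $\eta$ of $E$ of type $z/|z|$, whose restriction to $\A_\QQ^\times$ is the quadratic character of $E$. If $k_j\ge1$, let $\rho_j$ be the automorphic induction of $\eta^{k_j}$ to $\QQ$. If $k_j=0$, let $\rho_j$ be a quadratic character of $\QQ$ with the required archimedean component. Twist each $\rho_j$ by an even quadratic character ramified at a new prime of its own. In the linear case the number of one-dimensional $\rho_j$ is odd, and we redefine one of them so that $\prod_j\det\rho_j^{b_j}=1$. The $\rho_j$ remain distinct.

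Let $F_0$ be a real quadratic field in which all the ramified primes split. Put $\dot F=F_0$ in the real case and $\dot F=F_0E$ in the complex case. Then $\dot M=\boxplus_j\,(\rho_j)_{\dot F}\boxtimes S_{b_j}$ is a discrete parameter, equal to $Y$ at both archimedean places. We take the additive character and the Whittaker datum to come from $\QQ$, with the sign required by the given local character.

In the complex case no symplectic root numbers occur in $\epsilon_{\dot M}$. In the real case, let $\tau=\rho_i\times\rho_j$ or $\rho_j$ be symplectic, and let $\omega$ be the quadratic character of $F_0$. Then
\[
\epsilon(\tfrac12,\tau_{F_0})=\epsilon(\tfrac12,\tau)\,\epsilon(\tfrac12,\tau\otimes\omega)=\omega_\infty(-1)^{\dim\tau/2}=1.
\]
So $\epsilon_{\dot M}=1$. By (A1) and (A2) there is a discrete representation $\dot\pi$ with parameter $\dot M$, with component $\pi_0$ at both archimedean places and trivial character at all finite places.

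Globalize $\delta$ to a cuspidal representation $\sigma_0$ over $\dot F$ in the same way, using $\eta^k$ itself in the complex case. Fix a prime $p$ at which everything is unramified. Let $\sigma$ be the twist of $\sigma_0$ by an even Dirichlet character $\chi$ of conductor $p^i$. The set $S$ in \eqref{GK} can be chosen independently of $\chi$. For large $i$ the following hold.
\begin{itemize}
\item $\sigma$ is not self-dual.
\item For finite $v\in S$, the factors $L_v(z,\sigma\times\rho_j)$ have no real pole. Indeed, they are trivial if $v\mid p$. Otherwise the value of $\chi$ at a uniformizer is a root of unity whose order tends to infinity with $i$.
\item $L(\frac12,\sigma\times\rho_j)\ne0$ whenever $b_j=2s_0$. Indeed, by \eqref{odd} this is a product of central values of $\chi$-twists of fixed CM newforms of even weight over $\QQ$. By Rohrlich's theorem \cite{Ro}, each of them vanishes for only finitely many $\chi$ of $p$-power conductor.
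\end{itemize}
Let $o$ be the order of the pole of our operator at $s_0$, and $d$ that of $\prod_jL(s-\frac{b_j-1}2,\delta\times\delta_j)$. All the completed values $L(s_0-\frac{b_j-1}2,\sigma\times\rho_j)$ are nonzero. So the scalar in \eqref{GK} vanishes to order at most $2d$ at $s_0$. No unnormalized local operator vanishes at a point, and the two archimedean ones contribute a pole of order $2o$. By Proposition \ref{pole}, $\MM(s)$ is holomorphic at $s_0$. Hence $o\le d$.
\end{proof}

\begin{thm}\label{cent}
Let $s_0>0$, and assume that $\sigma\boxtimes S_{2s_0+1}$ is not a summand of $M$. If some $E(f,s)$ has a pole at $s_0$, then $L(\frac12,\sigma\times\rho)\ne0$ for every summand $\rho\boxtimes S_{2s_0}$ of $M$.
\end{thm}
\begin{proof}
We claim that $\MM_v(s)/\prod_jL_v(s-\frac{b_j-1}2,\sigma\times\rho_j)$ is holomorphic for $\Re s\ge\frac12$. Write $\sigma_v$ as a product of representations $\delta|\cdot|^x$ with $|x|<\frac12$, and use (A3). Then $\MM_v(s)$ is induced, on a subquotient, by a product of operators of three kinds.

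The operators exchanging $\delta|\cdot|^{s+x}$ and $\delta'^\vee|\cdot|^{-s-x'}$ converge. Those of $\delta|\cdot|^{s+x}\rtimes\pi_0$ are covered by Lemma \ref{gp}. Up to twists and duality, the remaining ones exchange $\delta|\cdot|^z$ and some $u(\delta',b)$, where $z=s+x\pm y_i$ has real part greater than $-\frac12$. In this range the normalized operator is holomorphic \cite[I.6.3]{MW89}; see also \cite[\S4]{MS}. Up to an $\epsilon$-factor, its normalizing factor is $L(z-\frac{b-1}2,\delta\times\delta'^\vee)/L(z+\frac{b+1}2,\delta\times\delta'^\vee)$. The claim follows.

By Proposition \ref{pole}, $\sigma$ is self-dual, $s_0\in\frac12\ZZ$, and $\MM(s)$ has a pole at $s_0$. By \eqref{GK} and the claim, so has
\[
L^S(2s,\sigma,\mathbf r)\prod_jL(s-\tfrac{b_j-1}2,\sigma\times\rho_j).
\]
A factor can have a pole only if it is the first one and $s_0=\frac12$, or if it belongs to the summand $\sigma\boxtimes S_{2s_0-1}$ and $s_0>\frac12$. Such a pole is simple. So no factor vanishes at $s_0$.
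\end{proof}

\section{\textbf{Non-vanishing of the Fourier--Jacobi periods of residues}}\label{s5}

\subsection{Convergence}
Call an estimate \emph{tame} if its constant is bounded by a product of continuous seminorms of $\vi$ and $\xi$, times a power of their common level. The estimate from \cite[I.2.10]{MW} recalled in \S\ref{asy} is tame. When $\vi$ and $\xi$ are translated, the constant in a tame estimate grows polynomially in the adelic height.

\begin{lem}\label{fj}
Let $\vi$ be a smooth automorphic form on $\wt G_n(\A)$, and let $1\le j\le m$. Suppose that $p(\partial_j)$ annihilates its normalized constant term along the stabilizer of an isotropic $j$-space. Then $p(\partial_j-\frac j2)\FJ(\vi,\xi)^\natural$ is $j$-negligible, with tame estimates.
\end{lem}
\begin{proof}
Let $Q\subset G_m$ and $Q'\subset G_n$ be the stabilizers of $X=X_j$, with unipotent radicals $U_Q$ and $U_{Q'}$. Let $\Theta^0$ be the constant term of $\Theta(\xi)$ along $U_Q$. It transforms under $\GL(X)$ by $\gamma_\psi^{-1}|\det|^{1/2}$. If $r=0$, the lemma follows because exponents add.

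Let $r\ge1$. It suffices to treat $C_r=\FJ(\vi,\xi)_Q$, and we do so by the exchange of roots of \cite[Chapter 7]{GRS}. Let $z_1,\dots,z_r$ be a basis of $Z$ adapted to the flag. Consider the root groups $Y_i=\mathrm{Hom}(X,Fz_i)\subset N_r$ and $Y_i^-=\mathrm{Hom}(Fz_i,X)\subset U_{Q'}$. Put $V=U_Q(N_r\cap Q')$. For $0\le i<r$ put
\[
V_i=V\,Y_1\cdots Y_i\,Y_{i+2}^-\cdots Y_r^-,\qquad C_i(\vi,\xi)(h)=\int_{[V_i]}\vi(vh)\Theta^0(vh)\,dv,
\]
where $v\mapsto\Theta^0(vh)$ is extended from $V$ by invariance under the added root groups. We have $\Theta(\xi)(h)=\sum_{y\in Y_r(F)}\Theta^0(yh)$. For $i<r$, the commutator and the character of $N_r$ put $Y_i$ and $Y_{i+1}^-$ in duality. Unfolding for $i=r$, and \cite[Lemma 7.1]{GRS} for $i<r$, give $C_i(h)=\int_{Y_i(\A)}C_{i-1}(yh)\,dy$. For $h$ in the Levi subgroup of $Q$, this reads
\begin{equation}\label{exch}
C_i(\vi,\xi)(h)=|\det h|_X|^{-1}\int_{Y_i(\A)}C_{i-1}(y\vi,y\xi)(h)\,dy.
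\end{equation}

Now $V_0\subset Q'$, and $[V_0]$ is compact. Let $h$ lie in the Siegel set and $v$ in a compact subset of $V_0(\A)$. The $G_{n-j}$-component of $vh$ has operator norm $O(e^{t_{j+1}+\dots+t_m})$. After reducing it modulo $G_{n-j}(F)$, we find that $vh$ lies in a Siegel set of $G_n$, with $j$-th coordinate at least $t_j-O(1)$. So replacing $\vi$ by $\vi_{Q'}$ changes $C_0$ by a $j$-negligible function. Since $\delta_{Q'}^{1/2}=\delta_Q^{1/2}|\det|^r$, it follows that
\[
p\bigl(\partial_j-\tfrac j2-(r-i)j\bigr)C_i^\natural\quad\text{is $j$-negligible, with tame estimates,}
\]
for $i=0$.

This assertion passes from $i-1$ to $i$ by \eqref{exch}. Indeed, the constants for the integrand grow polynomially in $y$. Let $Y_{i+1}^-$ act on $\vi$ if $i<r$, and let the Heisenberg subgroup dual to $Y_r$ act on $\xi$ if $i=r$. This action multiplies the integrand by an arbitrary character of $y$. Consequently the finite part of $y$ is confined to a lattice of size polynomial in the level. Also, multiplication by a polynomial in $y_\infty$ amounts to differentiating $\vi$ or $\xi$. So the constants decay rapidly in $y$, and can be integrated.
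\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(1)]
By Lemma \ref{words}(2), the $j$-exponents of $\vi^\natural$ and of $\vi'^\natural$ are at most $-j/2$. By Lemma \ref{fj}, those of $\FJ(\vi,\xi)^\natural\vi'^\natural$ are at most $-j/2$ as well. The Haar measure on the Siegel set has density $\delta_B^{-1}$, so Lemma \ref{ode} gives the convergence. It also shows that the integral of the absolute value has a tame bound. In particular $\PP$ is continuous.
\end{proof}

\subsection{The zeta integral}
For $\sigma$ unitary cuspidal on $\GL_a$, put
\[
R^S(s)=\frac{L^S(s+\frac12,\sigma\times N)}{L^S(s+1,\sigma\times M)\,L^S(2s+1,\sigma,\mathbf r)}.
\]

\begin{thm}\label{raise}
Suppose that $\PP$ is nonzero on $\pi\boxtimes\pi'\boxtimes\nu$, and let $S$ be sufficiently large. Let $s_0\ne0$ be a pole of $R^S$ with $\Re s_0\ge0$. Then $s_0$ is real, and a polar Laurent coefficient at $s_0$ of some $E(f,s)$ has a nonzero period with $\pi'$.
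\end{thm}
\begin{proof}
Choose $K$-finite factorizable vectors $f_0\in\sigma\otimes\pi$, $\vi'\in\pi'$ and $\xi\in\nu$ with $\PP(\WW f_0,\vi',\xi)\ne0$. Let $S$ contain the dyadic places and all places where the data are ramified. We take a flat section with $f(1)=f_0$, spherical outside $S$. At the finite places of $S$, we take it supported on $P$ times a small compact open subgroup. Put
\[
\Phi_s=\FJ(E(f,s),\xi),\qquad \mathcal Z(s)=\int_{[G_m]}\Phi_s(g)\vi'(g)\,dg.
\]

\textbf{Step 1: Unfolding.} The cell $PU$ is stable under $N_{r+a}G_m$. By the support condition, only its rational points contribute to $E(f,s)$ on this group. So for $\Re s\gg0$,
\begin{equation}\label{unf}
\Phi_s=\int_{U(\A)}\FJ(\WW f_s(u),u\xi)\,du.
\end{equation}
Let $\mathbf v$ be a basis vector of $\wedge^aZ_a^*$. The coordinates of $u^{-1}\mathbf v$ include a system of coordinates on $U$. In any tame estimate, the constant for the integrand is $O(\|u^{-1}\mathbf v\|^{C-\Re s})$. Hence we may integrate \eqref{unf} against $\vi'$ and interchange the integrals. Applying Proposition \ref{unr} at each $v\notin S$, we obtain
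\[
\mathcal Z(s)=R^S(s)\mathcal Z_S(s),\qquad \mathcal Z_S(s)=\int_{U(F_S)}\PP(\WW f_s(u),\vi',u\xi)\,du.
\]

At each archimedean place, choose a $K$-invariant inner product for which $\mathbf v$ has norm one, and put $\beta(g)=|(g^{-1}\mathbf v,\mathbf v)|^2/\|g^{-1}\mathbf v\|^2$. This is a $K$-finite function on $P\backslash G_{n+a}$. On $U$ it equals $\|u^{-1}\mathbf v\|^{-2}$, so it decays polynomially and attains its maximum only at $1$. Replace $f$ by $\beta^kf$. For large $k$, the integral $\mathcal Z_S(s)$ converges for $\Re s>-1$. After normalization, the functions $\beta^k$ form an approximate identity on $U(F_\infty)$. So for large $k$ we have $\mathcal Z_S(s_0)\ne0$, and the meromorphic continuation of $\mathcal Z(s)$ has a pole at $s_0$.

\textbf{Step 2: The exponents of $\Phi_s$.} By Lemmas \ref{words} and \ref{fj}, the $j$-exponents of $\Phi_s^\natural$ belong to three finite families:
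\[
c\ \ (c\le0),\qquad -as+c\ \ (c\le\tfrac a2),\qquad as+c.
\]
The numbers $c$ are real and independent of $s$, and the last two families occur only if $j\ge a$. The estimates are locally uniform in $s$, once the poles of $E(f,s)$ are cleared.

We claim that the third family can be omitted. Let $J_s$ be the result of applying to $\Phi_s^\natural$ the operator belonging to the first two families. Then $p(\partial_j-as)J_s$ is $j$-negligible for a fixed polynomial $p$. Integrating from $t_j$ to $+\infty$, we obtain a $j$-negligible function $J_s'$, meromorphic in $s$, with $p(\partial_j-as)(J_s-J_s')=0$. By \eqref{unf}, for $\Re s\gg0$ the function $J_s$ is $O(e^{C|t|})$, with $C$ independent of $s$. So $J_s=J_s'$ for $\Re s\gg0$, and then for all $s$. This proves the claim.

It follows that the $j$-exponents of $\Phi_s^\natural\vi'^\natural$ are negative constants, or have the form $-as+c$ with $c\le0$. By Lemma \ref{ode}, the integral $\mathcal Z(s)$ converges locally uniformly for $\Re s>0$, once the poles are cleared. In this half-plane, the Laurent coefficients of $\mathcal Z(s)$ are thus the periods of those of $E(f,s)$. This proves the theorem if $\Re s_0>0$, because $E(f,s)$ has no pole at $s_0$ unless $\sigma|\cdot|^{i\operatorname{Im}s_0}$ is self-dual (Proposition \ref{pole}). Here and in the statement, $\sigma$ is normalized to have trivial central character on the positive real ideles, as every self-dual $\sigma$ is.

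\textbf{Step 3: The imaginary axis.} Put $\kappa_0(g)=\prod_j\chi(t_j)$, where $\chi\ge0$ is a cutoff function as in Lemma \ref{ode}, and $\kappa_0=1$ on a Siegel set covering $[G_m]$. Put $\kappa(g)=\kappa_0(g)/\sum_{\gamma\in B(F)\backslash G_m(F)}\kappa_0(\gamma g)$. By reduction theory, when $t_j$ is large only $\gamma\in Q_j(F)$ contribute to the sum, and $\kappa$ is independent of $t_j$. For $\Re s>0$ we have $\mathcal Z(s)=\int\mathcal J_s(t)\,dt$, where $\mathcal J_s$ is the integral of $\kappa\,\Phi_s^\natural\vi'^\natural$ over the compact variables. Let $q_{j,s}$ be the monic polynomial whose roots are the $j$-exponents just found. Integration by parts gives
\[
\prod_jq_{j,s}(0)\cdot\mathcal Z(s)=\int\prod_jq_{j,s}(\partial_j)\mathcal J_s(t)\,dt.
\]
By Lemma \ref{ode}, the right side is holomorphic wherever $E(f,s)$ is, and in particular on $\Re s=0$. The factor on the left vanishes only at real $s$. So $\mathcal Z(s)$ has no pole on $i\RR\smallsetminus\{0\}$, and the case $\Re s_0=0$ does not occur.
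\end{proof}

\section{\textbf{Non-tempered GGP conjecture}}\label{s6}

\subsection{The order of $L(z,M,N)$}
Let $(M,N)$ be relevant, written as in \eqref{rel}. Call a pair $\{i,j\}$ \emph{special} if $(b_i,b_i')=(b_j',b_j)$. The following computation is the one underlying \cite[Theorem 9.7]{GGP20}.

\begin{lem}\label{order}
We have $\ord_{z=0}L(z,M,N)=\sum_{\{i,j\}\ \mathrm{special}}\ord_{s=1/2}L(s,\rho_i\times\rho_j)$.
\end{lem}
\begin{proof}
The representation $S_b\otimes S_c$ has $\min(b,c)$ irreducible constituents. For $i\ne j$ put
\[
c_{ij}=\min(b_i,b_j')+\min(b_j,b_i')-\min(b_i,b_j)-\min(b_i',b_j').
\]
Since $(b_i,b_i')$ and $(b_j,b_j')$ are pairs of consecutive integers, $c_{ij}=0$ unless $\{b_i,b_i'\}=\{b_j,b_j'\}$. For a special pair, $c_{ij}=1$.

If $\rho_i$ and $\rho_j$ have opposite types, then $b_i\not\equiv b_j\pmod 2$, and $L(s,\rho_i\times\rho_j)$ is evaluated on $\frac12+\ZZ$. Each constituent involves the central point once. So the contribution is $c_{ij}\ord_{s=1/2}L(s,\rho_i\times\rho_j)$, and $c_{ij}\neq0$ only for special pairs.

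If they have the same type, the arguments are integers, and only the poles at $0$ and $1$ for $\rho_i=\rho_j$ matter. By discreteness $b_i\ne b_j$ and $b_i'\ne b_j'$. So the contribution is $-2c_{ij}=0$.

Finally let $i=j$ and $\{b_i,b_i'\}=\{k,k+1\}$. The numerator has a pole of order $2k$. The denominator has one of order $2\lfloor\frac k2\rfloor+2\lfloor\frac{k+1}2\rfloor=2k$.
\end{proof}

\subsection{Relevance and non-vanishing}
\begin{proof}[Proof of Theorem \ref{A}(2)]
For $\rho$ self-dual cuspidal and $x\in\frac12\ZZ$, let $\mu_\rho(x)$ and $\mu'_\rho(x)$ be the multiplicities of $\rho|\cdot|^x$ in $\phi_M$ and $\phi_N$. Put $e_\rho(x)=\mu'_\rho(x-\frac12)-\mu_\rho(x)$. Then
\begin{equation}\label{Re}
R^S(s)=L^S(2s+1,\sigma,\mathbf r)^{-1}\prod_{\rho,x}L^S(s+1-x,\sigma\times\rho)^{e_\rho(x)}.
\end{equation}
For self-dual $\sigma$, the function $L^S(z,\sigma\times\rho)$ has no zero in $\Re z\ge1$. It has a pole only at $z=1$, and exactly when $\rho=\sigma$.

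\textbf{Step 1: One replacement.} Suppose that $e_\sigma(s_0)>0$ for some $\sigma$ and some $s_0>0$. Choose such a pair with $s_0$ maximal. In \eqref{Re}, the factors with $x>s_0$ have nonpositive exponents, so they do not vanish at $s_0$. Nor do the factors with $x\le s_0$. Hence $R^S$ has a pole at $s_0$.

The positive integer $e_\sigma(s_0)-e_\sigma(s_0+1)$ is the multiplicity of $\sigma\boxtimes S_{2s_0}$ in $N$, minus that of $\sigma\boxtimes S_{2s_0+1}$ in $M$. Both multiplicities are at most one. So $e_\sigma(s_0)=1$, and $\sigma\boxtimes S_{2s_0+1}$ is not a summand of $M$. By Theorem \ref{raise} and Proposition \ref{pole}, there is a discrete representation $\pi^+$ of $\wt G_{n+a}$, with parameter $M^+$, which has a nonzero period with $\pi'$. By Theorem \ref{cent},
\begin{equation}\label{nv}
L(\tfrac12,\sigma\times\rho)\ne0\quad\text{for every summand }\rho\boxtimes S_{2s_0}\text{ of }M.
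\end{equation}
Replace $\pi$ by $\pi^+$. Among the numbers $e_\rho(x)$ with $x>0$, only $e_\sigma(s_0)$ changes, and it becomes zero.

\textbf{Step 2: Relevance.} Repeat Step 1 as long as possible. The successive values of $s_0$ do not increase. We end with a pair whose period is nonzero, and for which $e_\rho(x)\le0$ for all $\rho$ and all $x>0$.

Suppose that $e_\rho(x)<0$ for this final pair and some $x>0$. The function $L(z,\rho)$ has infinitely many zeros, symmetric about $\frac12$. So it has a non-real zero $z_1$ with $\Re z_1\ge\frac12$. Take $\sigma=\mathbf1$ and $s_1=z_1-1+x$, so that $\Re s_1\ge0$. No factor of \eqref{Re} vanishes at $s_1$, and one has a pole there. This contradicts Theorem \ref{raise}. So $e_\rho(x)=0$ for the final pair, for all $x>0$. Negative values were never changed, so the original pair satisfies
\begin{equation}\label{i1}
\mu_\rho(x)\le\mu'_\rho(x-\tfrac12)\qquad(x>0).
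\end{equation}

Next fix $x>0$, and stop the process when exactly the replacements with $s_0\ge x+\frac12$ have been made. In the resulting parameter, $\rho|\cdot|^{x+1/2}$ has multiplicity $\mu'_\rho(x)$, while $\rho|\cdot|^{x-1/2}$ still has its original multiplicity $\mu_\rho(x-\frac12)$. In any $A$-parameter the first multiplicity is at most the second. So
\begin{equation}\label{i2}
\mu'_\rho(x)\le\mu_\rho(x-\tfrac12)\qquad(x>0).
\end{equation}
List the dimensions of the $S_b$ attached to $\rho$ in $M$ and in $N$ in decreasing order, as $b_1,b_2,\dots$ and $b_1',b_2',\dots$, and pad the shorter list with zeros. Inequalities \eqref{i1} and \eqref{i2} say that $|b_i-b_i'|\le1$. Positive entries of the two lists have opposite parities. Hence $|b_i-b_i'|=1$, and $(M,N)$ is relevant.

\textbf{Step 3: The central values.} In the notation \eqref{rel}, for $x>0$ the number $e_\rho(x)$ counts the indices $i$ with $\rho_i=\rho$ and $(b_i,b_i')=(2x-1,2x)$. So the process makes one replacement for each $i$ with $b_i'=b_i+1$. It takes place at $s_0=b_i'/2$, and changes $\rho_i\boxtimes S_{b_i}$ into $\rho_i\boxtimes S_{b_i+2}$. The summands with $b_j=b_j'+1$ are never changed.

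Let $\{i,j\}$ be special, with $b_i'=b_j=b_i+1$. When the replacement for $i$ is made, $\rho_j\boxtimes S_{2s_0}$ is a summand of the current parameter. By \eqref{nv}, $L(\frac12,\rho_i\times\rho_j)\ne0$. Lemma \ref{order} completes the proof.
\end{proof}

\subsection{The converse}
\begin{proof}[Proof of Theorem \ref{B}]
(1) The pairs $(b_i,b_i')$ are $(2,3)$ and $(1,0)$. So $(M,N)$ is relevant and has no special pair. By Lemma \ref{order}, $L(z,M,N)|_{z=0}\ne0$. The trivial representation has parameter $N$.

The packets of $M$ are described in \cite[\S8]{GI21}. At the real place all four characters of the component group occur, so $M$ occurs in the discrete spectrum by (A1). Let $\alpha$ be the generator of the component group attached to the summand $S_2$. Then $\epsilon_M(\alpha)=\epsilon(\frac12,\rho)=-1$. At every place, $\alpha$ lies in the connected group $\GL_1(\CC)$ centralizing $|\cdot|^{1/2}\oplus|\cdot|^{-1/2}\subset\phi_{M_v}$. By (A2), the character of each member of the local $L$-packet is trivial on $\alpha$. So no tensor product of such members satisfies the multiplicity formula.

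(2) Let $d\in F^\times$ be a non-square, and put $V=\langle d\rangle\oplus\langle-1\rangle$. Choose two finite places $v_1,v_2$ at which $d$ is a square. Choose a character $\eta$ of $[\SO(V)]$ with $\eta^2\ne1$ which is trivial at $v_1$ and $v_2$. Such a character is obtained by restricting a cubic Hecke character of $F(\sqrt d)$, given by the Grunwald--Wang theorem. The theta lift of $\eta$ to $\Sp_2$ is nonzero and cuspidal. Let $\pi'$ be an irreducible constituent of its complex conjugate.

For the theta series $\theta_d(\xi_1)$ of the line $\langle d\rangle$, the period $\PP(\theta_d(\xi_1),\vi',\xi_2)$ is the value at the identity of the theta lift of $\vi'$ to $\mathrm O(V)$, formed with $\xi_1\otimes\xi_2$. The lift of $\pi'$ is nonzero, and it is semisimple because $[\mathrm O(V)]$ is compact. By Howe duality, its constituents all have the same component at $v_i$. This component is trivial on $\SO(V)$. It is not the determinant, which does not lift to $\Sp_2$. So it is trivial, and $\pi'_{v_i}$ is the irreducible principal series $\mathbf1\rtimes1$. In particular, the lift is invariant under the reflection in $\langle d\rangle$ at $v_i$. So the period vanishes when $\xi_1$ is odd at $v_i$.

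The series $\theta_d(\xi_1)$ span the sum of the representations $\omega^T$, where $T$ runs over the finite sets of places of even cardinality. Here $\omega^T$ is the odd Weil representation at the places of $T$, and the even one elsewhere. These representations all have the same parameter $M$, and they are cuspidal for $T\neq\varnothing$. Some $\omega^{T_0}$ has a nonzero period with $\pi'$, and necessarily $v_1,v_2\notin T_0$. By Theorem \ref{A}, $(M,N)$ is relevant and $L(z,M,N)|_{z=0}\ne0$.

Put $\pi=\omega^{T_0\cup\{v_1,v_2\}}$. Its period with $\pi'$ vanishes. Away from $v_1$ and $v_2$ the local functionals exist, because they do for $\omega^{T_0}$. At $v=v_i$, for odd $\xi_1$, consider
\[
\xi_1\otimes\xi_2\longmapsto\int_{F_v}\xi_1(x)\,\xi_2(\sqrt d\,x)\,|x|^{-1}dx.
\]
The integral converges because $\xi_1$ vanishes near $0$. This functional is nonzero, and it transforms by $\delta_B^{1/2}$ under the Borel subgroup. By Frobenius reciprocity it gives a nonzero map from $\pi_v\otimes\nu_v$ to $\mathbf1\rtimes1\simeq\pi_v'^\vee$, as required.
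\end{proof}

\end{document}
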